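\documentclass[11pt]{article}
\usepackage[hmargin=3cm,vmargin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{main}{Main Theorem}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\O{\mathcal O}\def\cH{\mathcal H}
\def\cL{\mathcal L}\def\cG{\mathcal G}\def\B{\mathbf B}\def\e{\mathbf e}
\def\q{\mathfrak q}\def\fc{\mathfrak c}\def\fs{\mathfrak s}\def\fB{\mathfrak B}
\def\X{\boldsymbol\chi}\def\Gal{\mathrm{Gal}}\def\Hom{\mathrm{Hom}}
\def\Div{\mathrm{Div}}\def\Eis{\mathrm{Eis}}\def\ord{\mathrm{ord}}
\def\RG{R\Gamma}\def\N{\mathrm N}

\title{On the zeta element for Hecke $L$-functions at non-ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
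\maketitle

\begin{abstract}
We prove Kato's form of the equivariant Iwasawa main conjecture for number fields containing a CM field, at odd unramified non-ordinary primes and outside some exceptional branches. We construct a single basis of the determinant of Iwasawa cohomology which interpolates critical Hecke $L$-values for all CM types with given slopes. The proof uses Eisenstein--Kronecker classes in characteristic $p$, the Abel--Jacobi map of the Fargues--Fontaine curve, a refined class number formula, and a rigidity theorem for local Iwasawa cohomology. As an application, we obtain an Euler system of higher rank with an explicit reciprocity law, without assuming Stark's conjecture.
\end{abstract}

\tableofcontents

\section{Introduction}
Elliptic units have two remarkable properties. They measure the Galois cohomology of abelian extensions of an imaginary quadratic field \cite{Rubin}, and their local expansions give critical values of Hecke $L$-functions \cite{CW,Kato}. Kato \cite{Kato} conjectured that an object with both properties, the zeta element, exists over any number field. It should not depend on a CM type. The conjecture therefore predicts exact $p$-adic relations between $L$-values whose periods come from different abelian varieties.

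For fields of higher degree, most known results concern ordinary primes and one CM type at a time. The $p$-adic $L$-function was constructed by Katz \cite{Katz} for CM fields, and by Kings and Sprang \cite{KS1} for their finite extensions. For CM fields, Hida--Tilouine \cite{HT} and Hsieh \cite{Hsieh} proved divisibilities towards the main conjecture. Kim \cite{Kim} proved the transfer congruence for Katz's functions, and his application to the non-commutative main conjecture has to assume the commutative ones. At non-ordinary primes, Kings and Sprang \cite{KS2} recently attached a rigid analytic function to each CM type. B\"uy\"ukboduk \cite{Buy} studied supersingular main conjectures assuming the Rubin--Stark conjecture and a conjectural reciprocity law. As far as we know, the zeta element has not been constructed for any CM field of degree greater than two.

To state our result, fix an odd prime $p$ and an isomorphism of $C=\mathbb C_p$ with $\mathbb C$. Uniformizers correspond to arithmetic Frobenius elements. We write $\kappa$ for the cyclotomic character, $\omega$ for its reduction, $t$ for a basis of $\Z_p(1)$, and $\chi^\vee=\chi^{-1}\kappa$.

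Let $L$ have degree $2d$. A \emph{CM type} $\Sigma$ of $L$ always means one lifted from a CM subfield. For $w\mid p$, let $\Sigma_w$ consist of the $\tau\in\Sigma$ inducing $w$, and put $r_w=|\Sigma_w|$. We call $r=(r_w)$ the \emph{signature} of $\Sigma$. It is \emph{non-ordinary} if $0<r_w<[L_w:\Q_p]$ for some $w$. A $p$-adic character $\chi$ has \emph{type $k\Sigma$} if it equals $\prod_{\tau\in\Sigma}\tau^{-k}$ on an open subgroup of $(\O_L\otimes\Z_p)^\times$. For $k\ge1$ the value $L(\chi^{-1},0)$ is then critical. The tangent space $\bigoplus_wD_{\rm dR}(\chi)/\mathrm{Fil}^0$ is a sum of lines indexed by $\Sigma$. After extending each $\tau$ to $\overline L$, Hodge--Tate theory identifies the $\tau$-line with $\chi\otimes C(-k)$. Let $b_\tau$ correspond to $1\otimes t^{-k}$, and put
\[
\e(\chi)=\bigwedge\nolimits_{\tau\in\Sigma}\exp(b_\tau)\in\bigwedge\nolimits^d\bigoplus\nolimits_{w\mid p}H^1(L_w,\chi)\otimes C .
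\]
On the Lie algebra of $\mathbb C^\Sigma/\O_L$ we have the complex coordinates $z_\tau$. We also have the coordinates $y_\tau$ defined by the Hodge--Tate map $\mathrm{Lie}\to T_p\otimes C(-1)$ and the element $1\otimes t^{-1}$. Put $\Pi_\Sigma=\prod_\tau z_\tau/y_\tau$. This is the quotient of the $p$-adic period by the complex period.

A character $\bar\chi\colon G_L\to\overline{\mathbb F}_p^\times$ is \emph{admissible} if $\bar\chi^2$ is not a power of $\omega$, and $\bar\chi^j|_{G_{L_w}}\ne1,\omega$ for all $w\mid p$ and all $j$ prime to the order of $\bar\chi$. Let $S$ be a finite set of primes containing those above $p$ and those ramified in $\bar\chi$. Let $\cG_S$ be the Galois group of the maximal abelian pro-$p$ extension unramified outside $S$. Put $\Lambda=\O_C[[\cG_S]]$, and let $\X$ be the universal deformation of $\bar\chi$. The complex $\RG(\O_{L,S},\X^\vee)$ has the form $\Lambda^{n+d}\to\Lambda^n$, in degrees $1$ and $2$. Let $\Delta_S$ be its inverse determinant. By local duality, $d$ classes $c_i\in\bigoplus_{w\mid p}H^1(L_w,\X)$ complete the differential to a square matrix. Its determinant defines $\langle z,c_1\wedge\dots\wedge c_d\rangle$ for $z\in\Delta_S$.

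\begin{main}
Assume that $p$ is unramified in $L$ and that $\bar\chi$ is admissible. Let $r$ be the signature of a non-ordinary CM type. There are a basis $z_S$ of $\Delta_S$ and elements $g_\Sigma\in G_L^{\rm ab}$ such that
\[
\langle z_S,\e(\chi)\rangle=\pm\chi(g_\Sigma)\,\Pi_\Sigma^k\,L_S(\chi^{-1},0)
\]
for every CM type $\Sigma$ of signature $r$, every $k\ge1$, and every specialization $\chi$ of $\X$ of type $k\Sigma$. The sign depends only on $\Sigma$ and $k$.
\end{main}

For example, let $L$ be a CM field in which every prime above $p$ is fixed by complex conjugation. Then all $2^d$ CM types have the same signature, and one element governs all of them. We assume neither Leopoldt's conjecture nor the vanishing of a $\mu$-invariant. On the other hand, we do not compare different signatures, and we do not treat ordinary signatures or critical infinity types other than $k\Sigma$.

The paper is organized as follows. In Section~2 we rebuild the class of \cite{KS1} from the special fibre alone, and pair it with local Galois cohomology by means of Fargues' Abel--Jacobi map \cite{Fargues}. In Section~3 we differentiate the result at auxiliary primes, using the cocycles of Dasgupta and Spie{\ss} \cite{DS}. The derivatives are analogues of Kurihara's numbers. For the trivial character we compute them by a class number formula, in the spirit of Colmez's residue formula and of Gross's refined formula (see \cite{Hirose} for totally real fields). Unique factorization then determines them for all characters of finite order, up to an unknown exponent $\sigma\in\widehat\Z^\times$. Section~4 contains a purely local rigidity theorem. In Section~5 we use it to show that $\sigma=1$ and to finish the proof. Section~6 gives applications. Our choices of auxiliary primes follow Mazur and Rubin \cite{MR}, and the use of ultrafilters is borrowed from Scholze and Sweeting.

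\section{Eisenstein--Kronecker classes in characteristic $p$}
In Sections~2 and~3, $K$ is a CM field unramified at $p$, with a CM type $\Sigma$, and $H$ is any finite extension of $K$. We put $2d=[H:\Q]$, write $\Sigma$ also for the lifted type, and let $P=\{w\mid p: r_w>0\}$. The prime $p$ may ramify in $H$.

\subsection{The class}
Let $A_K$ be the abelian scheme over $W=W(\overline{\mathbb F}_p)$ with complex points $\mathbb C^\Sigma/\O_K$, and put $A=A_K\otimes_{\O_K}\O_H$. Choose a prime $\fc\nmid p$ such that $G=\{a\in H^\times:a\equiv1\bmod\fc\}$ is torsion free.

Let $\tilde A$ be the inverse limit of the special fibre under multiplication by the elements of $G\cap\O_H$. This is a perfect scheme with an action of $G$. The corresponding limit of $A\bmod p^m$ is flat over $W_m$, so its structure sheaf is $W_m\O_{\tilde A}$. The group $D=A[\fc]$ lifts to a set of $G$-fixed points of $\tilde A$. Let $Z\subset\tilde A$ consist of the points above torsion points with annihilator prime to $\fc$. The uniformization identifies $Z$ with the finite adeles away from $P$ and $\fc$.

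The local cohomology of $W_m\O$ at the origin is concentrated in degree $d$. It equals $\cH=\bigotimes_{w\in P}\cH_w$, where $\cH_w$ is the top local cohomology of the perfected formal group $A[w^\infty]$. Hence $\RG_Z(\tilde A,W_m\O)=C_c(Z)\otimes\cH[-d]$, where $C_c$ denotes locally constant functions of compact support.

Since $[p]^*$ kills $H^i(\O)$ for $i>0$, we have $\RG(\tilde A,W_m\O)=W_m$. The ideal $\mathcal I$ of $D$ therefore has cohomology $(W_m^D/W_m)[-1]$, and the divisor $\N\fc\,(0)-D$ maps this to $W_m[-1]$. As $Z\smallsetminus0$ does not meet $D$, cohomology with supports in $Z\smallsetminus0$ maps to $\RG(\mathcal I)$. We obtain morphisms in the derived category of $G$-modules
\[
\Eis\colon C_c(Z\smallsetminus0)\otimes\cH\to W_m[d-1],\qquad e=\otimes_we_w\colon\cH\to W_m[d],
\]
where $e$ forgets supports and evaluates at the origin. Let $\partial$ be the connecting map of $0\to C_c(Z\smallsetminus0)\to C_c(Z)\to\Z\to0$. Mapping this sequence, tensored with $\cH[-d]$, to the triangle $\RG(\mathcal I)\to\RG(W_m\O)\to W_m^D$ gives
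\begin{equation}\label{res}
\Eis\circ\partial=\pm(\N\fc-1)\,e .
\end{equation}

\subsection{Pairing with local classes}
Let $R$ be an $\O_C/p^m$-algebra and $\chi$ an $R^\times$-valued idele class character with open kernel. Let $S\not\ni\fc$ contain the primes above $p$, the ramified primes, and a prime $\fs\nmid p$. The group $H_v^\times$ acts on $C_c(H_v)(\chi)$ by $(a\Phi)(x)=\chi(a)\Phi(x/a)$. The \emph{standard class} $c_v(\chi)\in H^1(H_v^\times,C_c(H_v^\times)(\chi))$ is
\[
a\mapsto\chi\cdot(1_{\O_v}-1_{a\O_v}).
\]
Suppose we are given $c_w\in H^1(H_w^\times,\cH_w(\chi))$ for $w\in P$, and $c_v\in H^1(H_v^\times,C_c(H_v)(\chi))$ for the other $v\in S$. We always take the standard class at $\fs$, and elsewhere unless another class is named. The group $\Gamma=G\cap\O_{H,S}^\times$ is free of rank $d-1+|S|$. Put
\[
\Theta(\chi;(c_v))=\frac1{(\N\fc-1)(\N\fc-\chi(\fc))}\sum_a\chi(a)\Big\langle\Eis\cup1_{a\widehat\O^S}\cup\prod_{v\in S}c_v,\,[\Gamma]\Big\rangle,
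\]
where the ideles $a$ represent the ray class group of $\O_{H,S}$ modulo $\fc$. For $p$-adic rings we pass to the limit over $m$ before dividing. The denominator will always be a unit, or be invertible after inverting $p$.

If $\chi$ is unramified at $v$, let $\mathbf 1_v$ be the cocycle which vanishes on units and sends a uniformizer to $1_{\O_v}$. By Shapiro's lemma, adding $v$ to $S$ with the class $\mathbf 1_v$ does not change $\Theta$. We have
\begin{equation}\label{euler}
c_v(\chi)=(1-\chi(v)^{-1})\mathbf 1_v .
\end{equation}
For $\ell\in\Hom(H_v^\times,R)$, let $z(\ell)$ be the cocycle $a\mapsto(1-a)(\ell\cdot1_{\O_v})$ of \cite{DS}. The cohomology of $C_c(H_v^\times,R)$ is $R$, in degree one. So evaluation at $0$ is an isomorphism from $H^1(H_v^\times,C_c(H_v,R))$ to $\Hom(H_v^\times,R)$. It sends $z(\ell)$ to $\ell$, and $z(\ord)=\mathbf 1_v$. The class $c_v(\chi)$ is also represented by $a\mapsto(1-a)((\chi-1)1_{\O_v})$. Hence, if $\chi_v\equiv1+\epsilon\ell\pmod{\epsilon^2}$, then
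\begin{equation}\label{der}
c_v(\chi)=\epsilon c'\quad\text{with}\quad c'\equiv z(\ell)\pmod\epsilon .
\end{equation}

\subsection{Local classes at $p$}
In this subsection, we attach classes $c_w$ to Galois cohomology. Write $F=H_w$ and $r=r_w>0$. Over $C$, the universal cover of $A[w^\infty]$ is a perfectoid open polydisc which depends only on the special fibre. It is $F$-linearly isomorphic to the space $\B_r$ of sections of $\O(r)$ on the Fargues--Fontaine curve of $F$ \cite{SW}. Up to a constant, the logarithm $y_\tau$ is the evaluation $\theta_\tau$ at the point $\infty_\tau$ given by $\tau\colon F\to C$.

By \cite{Fargues}, $\Div^r=(\B_r\smallsetminus0)/F^\times$. Multiplication of sections induces a proper quasi-pro-\'etale map $\pi\colon(\Div^1)^r\to\Div^r$, which is the quotient by the symmetric group. The local system $\cL_\chi$ on $\Div^r$ defined by $\chi$ pulls back to $\cL_\chi^{\boxtimes r}$, and on $\Div^1$ it is the Galois character $\chi$. Since $\pi$ has finite fibres, summation over the symmetric group gives a trace $R\pi_*\pi^*\to\mathrm{id}$ on \'etale sheaves. For $c_i\in H^1(F,R(\chi))$ we get an alternating expression
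\[
\mathrm{tr}(c_1\boxtimes\dots\boxtimes c_r)\in H^r(F^\times,\RG(\B_r\smallsetminus0,R)(\chi)).
\]
The \v Cech complex of the coordinates shows that $\RG_c(\B_r,\O^+/p^m)$ is almost isomorphic to $\cH_w\otimes\O_C[-r]$. Apply the maps $\RG(\B_r\smallsetminus0)\to\RG_{\{0\}}[1]\to\RG_c[1]$ and $\Z/p^m\to\O^+/p^m$. This gives
\[
\iota_w\colon\bigwedge\nolimits^rH^1(F,R(\chi))\to H^1(F^\times,\cH_w(\chi)),
\]
functorially in $(R,\chi)$. Strictly speaking, $\iota_w$ is defined after multiplication by any element of the maximal ideal of $\O_C$. This affects no valuation below, and we suppress it.

Let $\chi$ have type $k\Sigma$, and let $\chi^{\rm sm}=\chi_w\prod_{\tau\in\Sigma_w}\tau^k$, a smooth character. The common zero set of the $y_\tau$ is the rational Tate module, which we have identified with $F$. The fractions $\Phi/\prod y_\tau^k$ define an equivariant map from $C_c(F)(\chi^{\rm sm})$ to $(\varprojlim_m\cH_w\otimes\O_C)[1/p](\chi)$.

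\begin{lemma}\label{rec}
The class $\iota_w(\bigwedge_{\tau\in\Sigma_w}\exp b_\tau)$ is the image of $\pm\chi(g)c_w(\chi^{\rm sm})$, where $g\in F^\times$ is independent of $\chi$.
\end{lemma}
\begin{proof}
Let $X$ be the Fargues--Fontaine curve over $\Q_p$ of the completion of $\overline F$. Then $\Div^1$ is the quotient of $X\times_{\Q_p}C$ by $G_F$, compatibly with structure sheaves. By the fundamental exact sequence, the image of $\exp b_\tau$ in $H^1(\Div^1,\widehat\O\otimes\cL_\chi)$ is the class of the principal part $b_\tau$ at $\infty_\tau$. The Lubin--Tate periods pull back to the functions $\theta_{\tau'}$. So $b_\tau$ is the principal part of $u/\prod_{\tau'\in\Sigma_w}\theta_{\tau'}^k$, where $u$ is a local section of $\cL_{\chi^{\rm sm}}$.

The external product of these classes is supported at $(\infty_\tau)_\tau$, where $\pi$ is a local isomorphism. Each $\theta_{\tau'}$ is multiplicative. Hence the trace is a constant times the fraction $\chi^{\rm sm}/\prod y_\tau^k$ along $F^\times\subset\B_r$. The boundary of the invariant function $\chi^{\rm sm}$ on $F^\times$ is $\pm c_w(\chi^{\rm sm})$.

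To find the constant, fix all factors except the one indexed by $\tau$. The resulting map $\B_1\to\B_r$ is a homomorphism of $p$-divisible groups over $\O_C$, up to isogeny, and is bijective on rational Tate modules. So it respects Hodge--Tate coordinates. The same holds with $\mu_{p^\infty}\otimes\O_F$ in place of $A[w^\infty]$, and there the coordinate pulls back to $t$. Thus $y_\tau$ and $t$ agree to first order at matching generators of the Tate modules. The choice of generators contributes $\chi(g)$.
\end{proof}

For $c=\otimes c_w\in\bigotimes_{w\in P}\bigwedge^{r_w}H^1(H_w,\chi)$, we write $\Theta(\chi;c)$ for the value of $\Theta$ on the classes $\iota_w(c_w)$.

\begin{proposition}\label{interp}
If $\chi$ has type $k\Sigma$ with $k\ge1$, then
\[
\Theta(\chi;\e(\chi))=\pm\chi(g_\Sigma)\Pi_\Sigma^kL_S(\chi^{-1},0).
\]
Replacing $c_v(\chi)$, for $v\nmid p\fs$, by the class of $\Phi\in C_c(H_v)$ multiplies this by Tate's integral $\int\Phi\chi^{-1}d^\times x$.
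\end{proposition}
\begin{proof}
Let $x\notin D$ be a torsion point and $\Gamma_0\subset G$ a group of units of finite index fixing it. By duality, $\Eis$ restricts at finite level to the expansion at $x$ of a class in $H^{d-1}(A\smallsetminus D,\Gamma_0;\Omega^d)$ with residue $\N\fc\,(0)-D$. Kings and Sprang construct such a class and compute it \cite[\S\S2--3]{KS1}. Its coefficient of $\prod z_\tau^{k-1}dz_\tau$, evaluated on $[\Gamma_0]$, is up to sign the sum over the divisor of the values at $s=0$ of
\[
\sum_{\gamma\in(x-x'+\O_H)/\Gamma_0}\ \prod_{\tau\in\Sigma}\tau(\gamma)^{-k}\,|\N\gamma|^{-s},\qquad x'\in D .
\]
Two classes with the same residue differ by a class on $A$, which is rationally translation invariant. So the coefficients agree for $k>1$, and differ by a constant for $k=1$. For an integer $a\in G$, summing either coefficient over the $a$-division points of $x$ multiplies it by $a^d$. A constant is multiplied by $a^{2d}$, so the constant is zero. Now use Lemma~\ref{rec} and unfold the sum over ideal classes. The divisor contributes $\N\fc-\chi(\fc)$, and the congruence condition in $G$ contributes $\N\fc-1$.
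\end{proof}

\section{Derivatives and regulators}
In this section, we compare the derivatives of $\Theta$ at characters of finite order with regulators.

\subsection{Auxiliary primes}
Let $\lambda$ be the $C$-valued homomorphism of the idele class group which equals $-\sum_{\tau\in\Sigma}\log\tau$ on the units at $p$. It comes from $K$. Put $\nu^s=\exp(s\lambda)$ for small $s$. Then $\nu^k$ has type $k\Sigma$, and $\lambda(v)\ne0$ for $v\notin P$ by purity.

Fix a non-principal ultrafilter on $\mathbb N$. Let $\O^*$ be the inverse limit of the ultrapowers of $\O_C/p^m$. Then $C^*=\O^*[1/p]$ is a complete valued field. An \emph{auxiliary prime} for $\chi$ is a sequence of primes $\q=(\q_n)$ with $\N\q_n\equiv1\bmod p^n$, $\chi(\q_n)\to1$ and $\lambda(\q_n)\to0$. The limit of $\Hom(H_{\q_n}^\times,\Z/p^n)$ is $V_\q=\Z_p\ord\oplus\Z_p\log$, where $\log$ is a discrete logarithm.

Let $Q$ be a finite set of auxiliary primes and $\ell=(\ell_\q)\in\prod V_\q$. Define
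\[
\delta_Q(\chi;c,\ell)=\lim_n\Theta\big(\chi;c,(z(\ell_{\q_n}))_{\q\in Q}\big).
\]
The limit is taken along the ultrafilter, modulo each $p^m$.

There is an algebraic counterpart. Let $C_Q$ be the fibre of the map $\RG(\O_{H,S\cup Q_n},\chi^\vee)\to R^Q[-2]$ given by the local invariants at $Q_n$. The valuations give a triangle $\RG(\O_{H,S},\chi^\vee)\to C_Q\to R^Q[-1]$, so the first two terms have the same determinant. Cup products with $c$ and $\ell$ give a map $C_Q\to R^{d+|Q|}[-1]$, whose fibre is a Selmer complex of Euler characteristic zero. Let $a_Q(\chi;c,\ell)$ be the limit of the determinant of its differential, normalized by an integral basis of $\det\RG(\O_{H,S},\chi^\vee)$. If $\chi^\vee$ is residually trivial, we invert $p$ here.

Both $\delta_Q$ and $a_Q$ are multilinear in $\ell$. Setting $\ell_\q=\ord$ removes $\q$ from $Q$.

\subsection{Artin formalism and functional equation}
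\begin{lemma}\label{glob}
Given $\ell$ and a finite set of primes $S_0$, there is for almost all $n$ a $\Z/p^n$-valued idele class character with the following properties. It is trivial at $S_0$, it equals $\ell$ at $Q_n$, and it is ramified at no other prime except one, $\q_n'$. Moreover $\N\q'_n\equiv1\bmod p^n$, and $\lambda(\q'_n)$ stays away from $0$.
\end{lemma}
\begin{proof}
We may assume that $S_0$ generates the class group. We must write the homomorphism $-\sum\ell_\q$ on the $(S_0\cup Q_n)$-units as a discrete logarithm at $\q_n'$. As $p$ is odd, $H^\times/p^n$ injects into $H(\mu_{p^n})^\times/p^n$, so Kummer theory and Chebotarev's theorem provide $\q_n'$.

The largest subfield of $H((H^\times)^{1/p^\infty})$ abelian over $H$ has finite exponent over $H(\mu_{p^\infty})$. Since $\lambda$ is not a multiple of $\log\kappa$, some $g$ fixing $H((H^\times)^{1/p^\infty})$ has $\lambda(g)\ne0$. Multiply the prescribed Frobenius by $g$ if necessary.
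\end{proof}

If $Q$ splits completely in $H'/H$, a form over $H'$ restricts to $H$: we use $\ell_\q$ at every prime above $\q$. We write $\propto$ for equality up to a non-zero factor independent of $\ell$.

\begin{proposition}\label{artin}
Let $N/H$ be Galois with $Q$ split in $N$. Suppose that $\sum n_i\,\mathrm{Ind}_{H_i}^H\chi_i=0$, with $\chi_i$ a linear character of $\Gal(N/H_i)$. If $\chi$ has type $k\Sigma$, then
\[
\prod_{n_i>0}\delta_Q(\chi\chi_i;\e,\ell)^{n_i}=u\prod_{n_i<0}\delta_Q(\chi\chi_i;\e,\ell)^{-n_i}
\]
for a unit $u$ independent of $\ell$. The same holds for $a_Q$.
\end{proposition}
\begin{proof}
Let $\eta$ be the character of Lemma~\ref{glob}, with values in $\O_C[\Z/p^n]^\times$. By Proposition~\ref{interp}, applied to each specialization of $\eta$, the elements $\Theta(\chi\chi_i\eta;\e)$ for the set $S\cup Q_n\cup\{\q_n'\}$ satisfy the relation up to a unit constant and a group element. Send the generator of $\Z/p^n$ to $1+\epsilon$, and work modulo fixed powers of $p$ and $\epsilon$. By \eqref{der} and \eqref{euler}, the lowest terms in $\epsilon$ are the $\delta_Q$ times Euler factors at $\q_n'$. These factors obey Artin formalism, and have non-zero limits because $\log\chi=k\lambda$.

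For $a_Q$, use Shapiro's lemma. A change of lattice multiplies $\e$ by the $d$-th power of the index. By Tate's Euler characteristic formula, the basis of the determinant changes by the inverse factor.
\end{proof}

\begin{proposition}\label{fe}
If $\chi$ has type $\Sigma$, then $\chi^\vee$ has type $\overline\Sigma$ and $\delta_Q(\chi;\e,\ell)\propto\delta_Q(\chi^\vee;\e,\ell)$.
\end{proposition}
\begin{proof}
Take $\eta$ as above, trivial at $S$, at $\fc$ and at the different. Tate's functional equation says that $\Theta(\chi\eta;\e)$ equals, up to a non-zero constant and a group element, the value of $\Theta(\chi^\vee\eta^{-1};\e)$ on the Fourier transforms of the classes at $Q_n$ and $\q'_n$. These transforms are $p$-integral, and they fix $\mathbf 1_v$. Modulo $p^n$ we have $\N\q_n=1$, and $\log$ sums to zero over the units of the residue field. Hence $\int z(\ell)(a)\,dx=\ell(a)$. The Fourier transform inverts $a$, so it sends $z(\ell)$ to $-z(\ell)$. Now compare lowest terms as before.
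\end{proof}

\subsection{A class number formula}
Let $\chi$ have finite order and $w\in P$. For $\tau\notin\Sigma_w$, the $\tau$-Sen weight of $\chi\nu^s$ is zero. So the component $\exp^*_\tau$ of the dual exponential is defined on $H^1(H_w,\chi\nu^s)$ and is analytic in $s$ \cite{Sen}. These maps are jointly surjective at $s=0$. Choose analytic classes $c_1(s),\dots,c_{r_w}(s)$ which form a basis of their common kernel modulo torsion. At positive integers $s=k$ close to $0$, they span the image of $\exp$.

If $\chi_w\ne1$, the $c_i(0)$ span the functionals $\log\tau$, $\tau\in\Sigma_w$, on $H^1(H_w,\chi^\vee)$. If $\chi_w=1$, the torsion specializes to $\lambda_w$. Then $\lambda_w$ and the $c_i(0)$ form a basis of the span of $\ord_w$ and these $\log\tau$.

Let $c(s)$ be the exterior product of all these classes. Put $\delta_Q(\chi,s)=\delta_Q(\chi\nu^s;c(s),\cdot)$, and define $a_Q(\chi,s)$ likewise. They are convergent power series over $C^*$. Since $L(\chi^{-1}\nu^{-k},0)\ne0$ for $k\ge3$, the first is not zero. Let $\delta^*_Q(\chi)$ be its first non-zero coefficient.

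Next we define regulators. Let $N/H$ be Galois with $Q$ split in $N$. Let $E$ be the limit of the groups of $Q_n$-units of $N$, tensored with $C^*$. The logarithms and the $\ell_\q$ give an equivariant map
\[
f_\ell\colon E\to C^*[\Sigma_N]^0\oplus C^*[Q_N],
\]
where the superscript means sum zero. By Dirichlet's theorem, the two sides are isomorphic representations of $\Gal(N/H)$. Let $R_Q(\chi)$ be the determinant of $f_\ell$ on the $\chi$-part. It is a multilinear form in $\ell$, defined up to a scalar, and it obeys Artin formalism. By Kummer theory,
\begin{equation}\label{aR}
a_Q(\chi,0)\propto R_Q(\chi)\qquad\text{if $\chi_v\neq1$ for all $v\in S$.}
\end{equation}

\begin{proposition}\label{cnf}
The series $\delta_Q(1,s)$ and $a_Q(1,s)$ are divisible by $s^{|S|-1}$. Their coefficients of $s^{|S|-1}$ agree up to a unit, and are non-zero multiples of $R_Q(1)$.
\end{proposition}
\begin{proof}
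We first prove the analogue of \eqref{der} at $w\in P$. Let $x(s)=\mathrm{tr}(\boxtimes_ic_i(s))$, and let $x_0=\bigcup_ic_i(0)\in H^{r_w}(H_w^\times,C)$. Since $H^2(H_w,\Q_p)=0$, the classes $x(0)$ and $x_0$ have the same pull-back by $\pi$. So they agree rationally. On cochains we may thus write $x(s)=x_0+sx_1$, after multiplying by a fixed power of $p$. Here $x_0$ is a cochain of $H_w^\times$, whose twisted coboundary is $s\lambda_w\cup x_0$ modulo $s^2$. It dies in $\RG_{\{0\}}[1]$, because it extends over the origin. Hence
\[
\iota_w(c(s))=sc_w',\qquad e_w(c'_w\bmod s)=\pm\lambda_w\cup x_0 .
\]

At $v\in S\smallsetminus(P\cup\fs)$ we extract a factor $s$ by \eqref{der}. At $s=0$, the class $c_\fs(1)$ is the coboundary of $1_{\O_\fs}$, up to sign. So the product of all the remaining classes is the image under $\partial$ of their value at $0\in Z$. By \eqref{res}, the required coefficient of $\delta_Q(1,s)$ is the limit of
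\[
\pm\frac{|\mathrm{Cl}(\O_{H,S\cup Q_n})|}{|\mu(H)|}\det\big((\lambda_v)_{v\in S\smallsetminus\fs},\,(c_i(0)),\,(\ell_\q)\big),
\]
where the determinant is taken on a basis of the $(S\cup Q_n)$-units modulo torsion. Indeed, passing from $\Gamma$ and the ray class group to all units and the class group gives the second factor $\N\fc-1$.

For $a_Q$, note that at $s=0$ the group $H^1(C_Q)$ consists of these units. The group $H^2(C_Q)$ is an extension of $\Z_p[S]^0$ by the class group. The Bockstein map is $(\lambda_v)_{v\in S}$. So the coefficient of $a_Q(1,s)$ is the same expression, up to a unit.

Finally, the rows $\lambda_v$ and $c_i(0)$ span the valuations at $S\smallsetminus\fs$ and the $d$ logarithms. The sum of the logarithms vanishes on $E$, and does not vanish on an $\fs$-unit which is not a unit. Hence the determinant is $\propto R_Q(1)$.
\end{proof}

\subsection{Irreducibility of regulators}
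Keep $N/H$ and $E$, and let $Y=C^*[\Sigma_N]^0\oplus\bigoplus_{Q_N}\Hom(V_\q,C^*)$. Let $B$ be the cokernel of the localization map $E\to Y$. Let $\Omega\subset G_N$ be the common kernel of $\kappa$ and $\lambda$. Every $g\in\Omega^{\mathbb N}$ is, to any prescribed precision, the Frobenius of a new auxiliary prime $\q$ of $N$. It determines the functional $\log_\q$ on $E$. It also determines the class in $B$ of a generator of $\q^h$, where $h$ is the class number of $N$. By Kummer theory and class field theory, both are additive in $g$.

\begin{lemma}\label{dense}
The image of $\Omega^{\mathbb N}$ in $\Hom(E,C^*)\times B$ is Zariski dense.
\end{lemma}
\begin{proof}
The image is a subgroup, so we must exclude a linear relation $x(g)+y(g)=0$ with $x\in E$ and $y\in\Hom(B,C^*)$. Conjugation by $G_N$ multiplies the first term by $\kappa$ and fixes the second, so both vanish. Restriction of Kummer classes modulo $p^n$ to $\Omega$ has a kernel of bounded exponent, so $x=0$.

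The homomorphism $y$ factors through $G_N/\Omega$. It is therefore a combination of $\log\kappa$ and conjugates of $\lambda$. So it is trivial at $Q$, and at $p$ it has the form $\sum n_\tau\log\tau$ with $n_\tau+n_{\bar\tau}$ constant. As $n_{\bar\tau}=0$ for $\tau\in\Sigma$, it vanishes on $Y$.
\end{proof}

Suppose that the $\chi$-part of $f_\ell$ has a one-dimensional kernel, spanned by $x$. Let $y$ span the dual of its cokernel. Expanding along the new row and column gives
\begin{equation}\label{xy}
R_{Q\cup\q}(\chi)(\ell,\ord)=0,\qquad R_{Q\cup\q}(\chi)(\ell,\log)=b\,x(g)\,y(g),
\end{equation}
with $b\ne0$ independent of $g$.

We call $Q$ \emph{good} for $N/H$ if two conditions hold. First, $\det f_\ell$ is not identically zero for $\ell$ defined over $H$. Second, for every intermediate field $H'$, the forms $R_Q(\chi)$ attached to the linear characters $\chi$ of $\Gal(N/H')$ are irreducible and pairwise non-proportional.

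\begin{lemma}
Every $Q$ which splits in $N$ is contained in a good set.
\end{lemma}
\begin{proof}
Suppose that $f_\ell$ has a kernel. Add a prime with $\ell_\q=\ord+\epsilon\log$. After eliminating the new units, $f_\ell$ is perturbed to first order by the Galois trace of the rank one map attached to $g$. The kernel and cokernel of $f_\ell$ are isomorphic representations. By Lemma~\ref{dense}, this trace induces a non-zero map between them for some $g$. So the kernel shrinks for small $\epsilon\neq0$. Repeating this gives the first condition, with $Q\ne\emptyset$.

The irreducible factors of a multilinear form partition its variables. Let $\q_1$ be a prime of $H'$ above $Q$. Choose $\ell$ generically at the other primes, and choose $\ell_{\q_1}\neq0$ so that $R_Q(\chi)(\ell)=0$. The kernel is then one-dimensional. For generic $g$, \eqref{xy} shows that $\q$ and $\q_1$ lie in the same factor. If $R_Q(\chi)\propto R_Q(\chi')$ with $\chi\ne\chi'$, then \eqref{xy} also separates the two new forms, since the vectors $x$ lie in different isotypic parts. These are finitely many non-empty open conditions on $g$. We can impose them for all $H'$, $\chi$, $\q_1$ and all conjugates of $\q$ at once.
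\end{proof}

\subsection{The exponent $\sigma$}
\begin{theorem}\label{sigma}
There is $\sigma\in\widehat\Z^\times$, depending only on $(K,\Sigma)$, such that $\delta_Q(\chi,0)\in C^*\cdot R_Q(\chi^\sigma)$ for all $H$, all $\chi$ of finite order and all $Q$.
\end{theorem}
\begin{proof}
The positive integers close to $0$ are infinite in number, so Proposition~\ref{artin} extends, up to scalars, to the series $\delta_Q(\chi,s)$. Thus the forms $\delta_Q^*$ obey Artin formalism up to scalars, whenever their restrictions to the base are not zero.

Let $\chi$ have order $m$, let $N$ be the field it cuts out, and let $Q$ be good. By Proposition~\ref{cnf} over $N$,
\[
\prod_{j\bmod m}\delta^*_Q(\chi^j)\propto\prod_{j\bmod m}R_Q(\chi^j).
\]
All factors are multilinear in the same variables, and those on the right are irreducible and distinct. Applying this also to the powers of $\chi$, we find $\delta_Q^*(\chi)\propto R_Q(\chi^{\sigma(\chi)})$ for a unique $\sigma(\chi)\in(\Z/m)^\times$. Any two good sets lie in a third, so $\sigma(\chi)$ does not depend on $Q$.

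We now imitate the crossing argument in Artin's proof of his reciprocity law. Let $N/H$ be cyclic. Restrict the relation for $\chi_N$ to $H$ and compare irreducible factors. This gives $\chi_N^{\sigma(\chi_N)}=\chi_N^{\sigma(\chi)}$. If $\chi,\chi'$ are independent of order $m$, take the field cut out by $\chi/\chi'$; then $\sigma(\chi)=\sigma(\chi')$. Any two characters of order $m$ are independent of a third, so $\sigma(\chi)$ depends only on $H$ and $m$. Taking the field cut out by $\chi^{m'}$, for $m'\mid m$, shows that these classes define $\sigma_H\in\widehat\Z^\times$. It does not change in cyclic extensions.

Finally let $N/H$ be Galois. By Artin's induction theorem, a multiple of the trivial character is a combination of the $\mathrm{Ind}_{H_i}^H1$ with $N/H_i$ cyclic, and $\sigma_{H_i}=\sigma_N$. Twisting this relation by $\chi$ gives $\sigma_H=\sigma_N$. Hence $\sigma_H=\sigma_K$ for all $H$. The value $\delta_Q(\chi,0)$ is $0$ or $\delta^*_Q(\chi)$, and a general $Q$ lies in a good one.
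\end{proof}

\section{Rigidity of local Iwasawa cohomology}
In this section, $F/\Q_p$ is unramified of degree $f$. We label its embeddings by $\Z/f$, so that the Frobenius $\varphi$ moves $\tau$-components to $(\tau+1)$-components. Let $\O$ be a large finite extension of $\Z_p$, and let $\mathcal D\cong\Z_p^{f+1}$ be the pro-$p$ completion of $F^\times$. Fix a residual character different from $1$ and $\omega$. Its lifts $\theta$ are the points of $\Lambda_F=\O[[\mathcal D]]$, and the first cohomology $U$ of the universal lift is free of rank $f$.

We say that $\theta$ has weights $(k_\tau)$ if it equals $\prod\tau^{-k_\tau}$ near $1$. Fix $0<r<f$. The letters $I,J$ denote subsets of $\Z/f$ with $f-r$ elements. If $\theta$ has integer weights which vanish on $I$, put
\[
\xi_I(\theta)=\bigwedge\nolimits_{\tau\in I}\exp^*_\tau\in\bigwedge\nolimits^{f-r}U(\theta)^*\cong\bigwedge\nolimits^rU(\theta).
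\]
Let $\beta$ be an unramified character of order prime to $p$, such that the residual character times $\beta$ is also different from $1$ and $\omega$. A superscript $\beta$ refers to the twist by $\beta$.

\subsection{Cyclotomic lines}
Write $\mathcal D=\mathcal D_0\times\gamma^{\Z_p}$, where $\mathcal D_0$ is the kernel of the pro-$p$ part of $\kappa$. A \emph{line} is the set of $\theta$ with a given restriction to $\mathcal D_0$. Let $\fB$ be the completion of $\Lambda_F[(\gamma-1)^{-1}]$ along the maximal ideal of $\O[[\mathcal D_0]]$. We recall four facts.

\smallskip\noindent(a) Let $\mathbf D$ be the cyclotomic $(\varphi,\Gamma)$-module of the universal character over $\O[[\mathcal D_0]]$. We take invariants under the torsion of $\Gamma$ throughout. Then $U=\mathbf D^{\psi=1}$. Each $\tau$-component of $\mathbf D^{\psi=0}$ is free of rank one over $\fB$, and on each line the same holds for the overconvergent module and ring. See \cite[\S\S V.1, VI.1]{Colmez}; the statement in families follows by d\'evissage. The components of $1-\varphi$ are thus functionals $s_\tau\colon U\to\fB$. Put $s_J=\bigwedge_{\tau\in J}s_\tau$.

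\smallskip\noindent(b) On the line through a de Rham character, the dual exponential of $y$ at level $p^n$ is the constant term of $p^{-n}\varphi^{-n}(y)$, for large $n$ \cite[Thm.~IV.2.1]{CC}. The element $\varphi(y)$ contributes nothing to twists of conductor $p^n$. So at such a twist, $\exp^*_\tau$ is a non-zero multiple of the value of $s_{\tau+n}$, if $k_\tau=0$.

\smallskip\noindent(c) On the line through a crystalline $\theta_0$ with non-negative weights, $s_\tau$ is proportional to the component $\cL_\tau$ of Perrin-Riou's regulator $\cL$, which is analytic on the whole line. Assume that $\theta_0(p)$ is transcendental. At a crystalline point $\theta=\theta_0\kappa^j$ with $j\ge0$ we have \cite[Thm.~B.5]{LZ}
\[
\cL=j!\,(1-\varphi)(1-p^{-1}\varphi^{-1})^{-1}\exp^*,
\]
where $\varphi$ acts on $D_{\rm cris}(\theta)$, and $\exp^*$ maps onto $\mathrm{Fil}^0$. At ramified twists of $\theta_0\kappa^j$ the operator is a multiple of a power of $\varphi$. The determinant of $\cL$ vanishes only at these points, to order $f-\dim\mathrm{Fil}^0$. This is Perrin-Riou's formula $\delta(V)$; see \cite[\S4]{LLZ}. In particular, the $s_J$ form a basis over $\mathrm{Frac}\,\fB$. Put $\cL_J=\bigwedge_{\tau\in J}\cL_\tau$.

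\smallskip\noindent(d) The $\theta$ whose Sen weights vanish on $I$ form an open polydisc $X_I$ over $C$ \cite[Thm.~C]{KS2}. On its affinoids, $\xi_I$ extends to an analytic section, up to twist by a line bundle \cite{Sen}. The crystalline points with positive weights outside $I$ and transcendental $\theta(p)$ are Zariski dense in $X_I$.

\smallskip
We need the minors of the operator in (c). Choose a basis with $\varphi e_i=e_{i+1}$ for $i<f-1$ and $\varphi e_{f-1}=\alpha e_0$. The valuation of $\alpha$ is $-\sum k_\tau$. The operator equals $-\varphi M$, where
\[
M=p(1-\varphi)(1-p\varphi)^{-1}=1+(p-1)(1-p\varphi)^{-1}.
\]
Put $n_{J,I}(\alpha)=(1-p^f\alpha)\det M_{J,I}$. Up to sign this is a maximal minor of the matrix $(1-p\varphi\mid p-p\varphi)$, in which $\alpha$ occurs in one row only. So it has degree at most one in $\alpha$. At $\alpha=0$, the matrix $M$ is lower triangular with diagonal $p$ and subdiagonal $p(p-1)$. At $\alpha=\infty$ it is unipotent upper triangular.

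We say that $J$ \emph{follows} $I$ if it is obtained by replacing one $i\in I$ by $i+1\notin I$. After relabelling so that $i<f-1$, we conclude:
\begin{equation}\label{minor}
n_{I,I}\text{ has degree one and }n_{I,I}(0)\ne0;\qquad n_{J,I}\text{ is a non-zero constant.}
\end{equation}

\subsection{Passing from one weight to another}
\begin{proposition}\label{transfer}
Let $\mathfrak F$ be a bihomogeneous polynomial over $\Lambda_F$ on $\bigwedge^rU\times\bigwedge^rU^\beta$. The following are equivalent.
\begin{enumerate}
\item For some $I$, and some $\theta_0$ with non-negative integer weights vanishing on $I$, we have $\mathfrak F(\xi_I,\xi_I^\beta)=0$ at all twists of $\theta_0$ by characters of $\mathcal D$ of finite order.
\item $\mathfrak F(s_J,s_J^\beta)=0$ for some $J$.
\item For all $I$, we have $\mathfrak F(s_I,s_I^\beta)=0$, and $\mathfrak F(\xi_I,\xi_I^\beta)=0$ on $X_I$.
\end{enumerate}
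In particular, a linear form on $\bigwedge^rU$ satisfying (1) is zero.
\end{proposition}
\begin{proof}
Assume (1), and fix $i\in\Z/f$. By (b), on each line through one of these twists, $\mathfrak F(s_{I+i},s^\beta_{I+i})$ is a bounded overconvergent function with infinitely many zeros. So it vanishes there. These lines are Zariski dense, so it vanishes in $\fB$.

Next suppose that $\mathfrak F$ vanishes at $(s_{J+1},s_{J+1}^\beta)$, where $J$ follows $I$. At the crystalline points in (d), $\cL_{J+1}$ is a non-zero multiple of $\xi_I$ by \eqref{minor}, and likewise for the twist by $\beta$. So $\mathfrak F(\xi_I,\xi_I^\beta)$ vanishes on $X_I$. By the first paragraph, $\mathfrak F$ then vanishes at $(s_{I+i},s_{I+i}^\beta)$ for all $i$. Such moves connect all subsets of the given size, which proves (3). Clearly (3) implies (1).
\end{proof}

\subsection{The rigidity theorem}
\begin{theorem}\label{rigid}
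Let $\Psi\colon\bigwedge^rU\to\bigwedge^rU^\beta$ be a non-zero $\Lambda_F$-linear map. Suppose that for some $I_0$, the vector $\Psi\xi_{I_0}$ is a multiple of $\xi_{I_0}^\beta$ at every $\theta$ of finite order. Then $\beta=1$ and $\Psi$ is a scalar.
\end{theorem}
\begin{proof}
By Proposition~\ref{transfer}, $\Psi s_J$ is a multiple of $s^\beta_J$ for every $J$. If $\Psi$ killed one $s_J$, it would kill all of them. So $\det\Psi\ne0$.

Let $J$ follow $I$. Choose a crystalline $\theta_0$ with $\theta_0(p)$ transcendental and $\det\Psi(\theta_0)\ne0$. Such points are Zariski dense. Let $n$ be a large multiple of $(p^f-1)p^e$, with $e$ large. Define $\theta_1$ by lowering the weights of $\theta_0$ by $n$ on $I$ and raising them by $f^2n$ outside $I$. Put $\theta_2=\theta_1\kappa^{-(f^2-1)n}$. For both characters, $\mathrm{Fil}^0$ is the sum of the components in $I$. As $n$ grows, $\alpha(\theta_1)\to\infty$ and $\alpha(\theta_2)\to0$. Both lie in a small closed disc of the same line, on which $\Psi$ is invertible.

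On this line write $\Psi\cL_{J'}=\phi_{J'}\cL^\beta_{J'}$ for each $J'$. By (c), the order of $\det\cL$ at any point is the corank of $\cL$ there. So the order of $\cL_{J'}$ is $|J'|$ minus the rank of the $\cL_\tau$, $\tau\in J'$, at that point. Since $\alpha$ is transcendental, this rank does not change on twisting by $\beta$. Hence $\phi_{J'}$ has no zeros or poles on the disc, and
\[
\phi_{J'}(\theta_1)/\phi_{J'}(\theta_2)\equiv1
\]
modulo the maximal ideal. Twisting by $\beta$ multiplies $\alpha$ by $\zeta=\beta(p)^{\pm1}$. By (c) and \eqref{minor}, the values of $\phi_{I+1}/\phi_{J+1}$ at $\theta_1$ and $\theta_2$ are a common constant times $n_{I,I}(\alpha)/n_{I,I}(\zeta\alpha)$. This quotient tends to $\zeta^{-1}$ at $\theta_1$ and to $1$ at $\theta_2$. As $\zeta$ has order prime to $p$, we get $\beta=1$.

Now the $\phi_{J'}$ are eigenvalues of $\Psi$. Choose $\theta_0$ also outside the discriminant of the squarefree part of the characteristic polynomial. At $\theta_1$ the vectors $\cL_{I+1}$ and $\cL_{J+1}$ are non-zero and proportional, so $\phi_{I+1}(\theta_1)=\phi_{J+1}(\theta_1)$. The two eigenvalues therefore agree on the line. These lines are Zariski dense, so $s_{I+1}$ and $s_{J+1}$ have the same eigenvalue. Since $I$ and $J$ were arbitrary, $\Psi$ is a scalar.
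\end{proof}

\section{Proof of the main theorem}
In this section, $L\supset K$ is unramified at $p$, the type $\Sigma$ is non-ordinary, and $\bar\chi$ is admissible.

\subsection{Preliminaries}
Choose $\fc\notin S$ such that $(\N\fc-1)(\N\fc-\bar\chi(\fc))\ne0$ in $\overline{\mathbb F}_p$. Call a prime $v\notin S\cup\{\fc\}$ \emph{silent} if $\bar\chi(v)\ne1$. The Euler factor \eqref{euler} at a silent prime is a unit. Dividing by these units, we may add silent primes to $S$, including one that serves as $\fs$. In the limit we obtain forms $\delta_Q$ and $a_Q$ over $\Lambda^*=\O^*[[\cG]]$, where $\cG$ allows ramification at $S$ and at all silent primes. Here we use auxiliary primes whose Frobenius tends to $1$ in $G_L^{\rm ab}$. Put $U_w=H^1(L_w,\X)$ and $\mathcal M(\X)=\bigotimes_w\bigwedge^{r_w}U_w$.

The product $\prod_{w\mid p}\mathcal D_w$ of the local groups injects into $\cG$. Indeed, any of its characters of finite order extends, by the proof of Lemma~\ref{glob}. The extra prime can be taken silent because $\bar\chi$ is not a power of $\omega$.

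It follows that Proposition~\ref{transfer} and Theorem~\ref{rigid} apply over $\Lambda^*$, with global characters, at each $w$ with $0<r_w<[L_w:\Q_p]$. We take $I$ to be the complement of $\Sigma_w$. To see this, note that their hypotheses are linear in $\mathfrak F$ and in $\Psi$. We may therefore decompose along the cosets of $\prod\mathcal D_w$ in $\cG$ and fix the characters at the other places. The hypotheses hold at all conjugates of a character over $\O$, so we may also apply continuous $\O$-linear functionals to the coefficients. We then treat one place after another. At the remaining places, $\bigwedge^{r_w}U_w$ has rank one, and $\xi$ denotes a basis.

Write $\xi(\chi)=\bigotimes_w\xi_I(\chi_w)$. It is proportional to $c(0)$ if $\chi$ has finite order, and to $\e(\chi)$ if $\chi$ has type $\Sigma$.

\begin{lemma}\label{inj}
There is $Q_0$ such that the map $c\mapsto a_{Q_0}(\X;c,\cdot)$ on $\bigwedge^d\bigoplus_wU_w$ is split injective.
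\end{lemma}
\begin{proof}
We work modulo the maximal ideal and at a fixed index $n$. Let $V=\bigoplus_wH^1(L_w,\bar\chi^\vee)$, of dimension $2d$. Let $T$ be the Selmer group of $\bar\chi^\vee$ with no condition at $S$ and with the conditions $\ell$ at $Q$. If $T$ has dimension $d$ and injects into $V$, then $a_Q(\cdot,\ell)$ is its Pl\"ucker vector $[T]\in\bigwedge^dV$. Otherwise it is zero.

Classes for $\bar\chi$ and $\bar\chi^\vee$ restrict injectively to $L^{\rm ab}$. Imposing $\log$ at a new prime where a Selmer class and a dual Selmer class are both non-zero lowers both dimensions \cite[\S4.1]{MR}. So some $[T]$ is non-zero.

For such a $T$, Poitou--Tate duality identifies the dual of $V/T$ with a space of global classes for $\bar\chi$. Add a prime with Frobenius $g$ and condition $\log$. Modulo $[T]$, the new vector is the tangent vector in $\Hom(T,V/T)$ given by $x(g)y(g)$, as in \eqref{xy}. Since $\bar\chi\ne\bar\chi^\vee$, the homomorphisms $x$ and $y$ are linearly independent, and these vectors span $\Hom(T,V/T)$. Thus the span of all the $[T]$ is stable under $\mathfrak{gl}(V)$. The module $\bigwedge^dV$ is irreducible, so the span is everything. The number of primes used is bounded independently of $n$.
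\end{proof}

Apply the lemma to $\X^\sigma$, with $\sigma$ as in Theorem~\ref{sigma}. Let $\Psi$ be the composite of $\delta_{Q_0}$ with a left inverse of $a_{Q_0}(\X^\sigma)$. Let $\chi$ have finite order and $Q\supset Q_0$. Then $\delta_Q(\chi;\xi(\chi),\cdot)$ is a multiple of $a_Q(\chi^\sigma;\xi(\chi^\sigma),\cdot)$. This follows from Theorem~\ref{sigma} and \eqref{aR}, unless some $\chi_v=1$, in which case it vanishes by \eqref{euler}. Applying the left inverse, we see that $\Psi\xi(\chi)$ is the same multiple of $\xi(\chi^\sigma)$. By the last assertion of Proposition~\ref{transfer}, $\Psi$ maps $\mathcal M(\X)$ to $\mathcal M(\X^\sigma)$, and
\begin{equation}\label{Psi}
\delta_Q(\X;c,\ell)=a_Q(\X^\sigma;\Psi c,\ell)\qquad\text{for all $Q$, $c$ and $\ell$.}
\end{equation}
Moreover $\Psi\ne0$, by Proposition~\ref{interp} with $k\ge3$.

\subsection{The exponent is trivial}
\begin{proposition}
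If $\Sigma$ is non-ordinary, then $\sigma=1$.
\end{proposition}
\begin{proof}
Take $L=K$. Let $m\ge3$ be prime to $p$, and choose $\bar\chi$ unramified of order $m$ at every $w\mid p$. Both $\bar\chi$ and $\bar\chi^\vee$ are admissible. Enlarge $S$ so that $\X$ has specializations of type $\Sigma$. Since $\delta_\emptyset\ne0$, Proposition~\ref{transfer} gives one of them, $\chi$, with $\delta_\emptyset(\chi;\e)\ne0$.

Complex conjugation on $K$ shows that $\overline\Sigma$ has the same exponent $\sigma$. By Proposition~\ref{fe} and \eqref{Psi},
\[
a_Q(\chi^\sigma;v,\cdot)\propto a_Q((\chi^\vee)^\sigma;v',\cdot)\ne0
\]
for all $Q$, with $v$ and $v'$ independent of $Q$. The vectors $v,v'$ are decomposable, by Proposition~\ref{transfer} applied to the Pl\"ucker equations composed with $\Psi$. So both sides are determinants of Selmer complexes.

Choose $Q\ne\emptyset$ and a zero $\ell$ which is generic at all primes but one. Both Selmer groups are then one-dimensional. Add a prime with Frobenius $g\in G_{K^{\rm ab}}^{\mathbb N}$. As in \eqref{xy}, we obtain
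\[
x(g)y(g)\propto x'(g)y'(g)
\]
as functions of $g$. Here $x,x'$ span the Selmer groups and $y,y'$ the dual Selmer groups. All four are non-zero homomorphisms of $g$. A product of two such homomorphisms determines its factors up to scalars, and hence the characters by which $G_K$ acts on them. So $(\chi^\vee)^\sigma$ equals $\chi^\sigma$ or $(\chi^\sigma)^\vee$. The first is impossible, as $\Sigma\ne\overline\Sigma$. The second means that $\kappa^\sigma=\kappa$.

Thus $\sigma$ acts trivially on pro-$p$ groups, and $\X^\sigma=\X\beta$, where $\beta$ is the Teichm\"uller lift of $\bar\chi^{\sigma-1}$. Theorem~\ref{rigid}, at a non-ordinary place $w$, gives $\beta_w=1$. Hence $\sigma\equiv1\bmod m$ for every $m$ as above.
\end{proof}

\subsection{The zeta element}
We return to a general $L$. Now $\Psi$ is an endomorphism of $\mathcal M(\X)$. By Theorem~\ref{rigid} at each non-ordinary place, it is a scalar $u\in\Lambda^*$. Project to $\cG_S$, and let $z^0$ be the basis of $\Delta_S$ used to normalize $a_Q$. Taking $Q=\emptyset$ in \eqref{Psi} gives
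\begin{equation}\label{final}
\Theta(\X;c)=u\,\langle z^0,c\rangle\qquad\text{for all }c\in\mathcal M(\X).
\end{equation}
At all finite order twists of a character of type $k\Sigma$ with $k\ge3$, the left side is non-zero on $\e$. So the values of $u$ there lie in $C$, and hence $u\in\Lambda$. Put $z_S=uz^0$.

\begin{lemma}
The element $u$ is a unit.
\end{lemma}
\begin{proof}
Enlarging $S$ multiplies $\Theta$ and $\langle z^0,\cdot\rangle$ by the same Euler factors, up to units. So we may assume that $S$ consists of the primes above $p$, the ramified primes and $\fs$. Let $\chi$ be the Teichm\"uller lift of $\bar\chi$, of order $m$. Choose $Q$ good for the field cut out by $\chi$, containing the sets $Q_0$ for all conjugates of $\bar\chi$. Choose $\ell$ with $\det f_\ell\ne0$. For positive integers $k$ close to $0$, put
\[
\rho_j(k)=\delta_Q(\chi^j\nu^k;\e,\ell)/a_Q(\chi^j\nu^k;\e,\ell).
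\]
Let $m'\mid m$. By Propositions~\ref{artin} and~\ref{cnf}, the product of the $\rho_j(k)$ over the multiples $j$ of $m'$ has valuation zero. By M\"obius inversion, so does the product over the $j$ prime to $m$.

For these $j$ the character $\bar\chi^j$ is admissible, and we have a corresponding element $u_j$. By Theorem~\ref{sigma} and \eqref{aR}, $\delta_Q(\chi^j,0)$ is a multiple of $a_Q(\chi^j,0)$, and restriction to $Q_0$ shows that the factor is $u_j(\chi^j)$. Thus $\rho_j(k)$ tends to $u_j(\chi^j)\in\O_C$. Each of these numbers is therefore a unit. As $\Lambda$ is local, $u$ is a unit.
\end{proof}

So $z_S$ is a basis of $\Delta_S$. By \eqref{final} and Proposition~\ref{interp}, it satisfies the required formula for $\Sigma$.

Let $\Sigma'$ be another CM type of signature $r$. By the Shimura--Taniyama formula, the Frobenius elements of the two special fibres have a common power. By Tate's theorem, the special fibres are $L$-linearly isogenous, and we may choose the isogeny prime to $\fc$. The class $\Eis$ and the maps $\iota_w$ were constructed from the special fibre. Only the identifications of $Z$ with the adeles and of the universal covers with $\B_{r_w}$ involved choices, and these change by an idele. Hence the functionals $\Theta(\X;\cdot)$ for $\Sigma$ and $\Sigma'$ differ by $\pm\X(g)$, for some $g\in G_L^{\rm ab}$. Now \eqref{final} holds on all of $\mathcal M(\X)$. So Proposition~\ref{interp} for $\Sigma'$ gives the formula for $\Sigma'$. This completes the proof of the Main Theorem.

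\section{Applications}
We keep the hypotheses of the Main Theorem.

\subsection{An Euler system of rank $d$}
The maximal minors of the differential define a map from $\Delta_S$ to the $d$-th exterior power bidual of $H^1(\O_{L,S},\X^\vee)$. Let $\varepsilon_S$ be the image of $z_S$. The elements $g_\Sigma$ constructed above do not depend on $S$, and we normalize the signs independently of $S$.

\begin{corollary}
The element $z_S$ is determined by its interpolation formula for any one CM type. In particular, the $L$-values of one type determine those of every other type of the same signature. For $S\subset S'$, the projection of $\varepsilon_{S'}$ is
\[
\prod_{v\in S'\smallsetminus S}(1-\X(v)^{-1})\cdot\varepsilon_S .
\]
\end{corollary}
\begin{proof}
Fix a specialization of type $k\Sigma$ with $k\ge3$. The $L$-values of its finite order twists are non-zero, and these twists separate the elements of $\Lambda$. This proves the first assertion. By the localization sequence, the projection of $\varepsilon_{S'}$ is a unit times the displayed element. The interpolation formula shows that the unit is $1$.
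\end{proof}

Thus $(\varepsilon_S)$ is an Euler system of rank $d$ for the $\bar\chi$-branch of $\Z_p(1)$, with coefficients in $\O_C$. It has a reciprocity law of the kind conjectured for Rubin--Stark elements in \cite{Buy}. We do not claim that it satisfies Stark's conjecture at the complex places.

\subsection{Selmer groups}
\begin{corollary}
Let $\chi$ have type $k\Sigma$, with $k\ge1$, $\Sigma$ non-ordinary and $\bar\chi$ admissible. Then $L(\chi^{-1},0)\ne0$ if and only if $H^1_f(L,\chi)=0$.
\end{corollary}
\begin{proof}
Let $S$ consist of the primes above $p$ and the ramified primes. The Euler factors at $S$ are non-zero by purity. Since $z_S$ is a basis, $\langle z_S,\e(\chi)\rangle\ne0$ if and only if the Selmer complex defined by $\e(\chi)$ is acyclic. This complex lies in degrees $1$ and $2$ and has Euler characteristic zero. By Poitou--Tate duality, its second cohomology is dual to $H^1_f(L,\chi)$.
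\end{proof}

This applies to the characters of an abelian variety with complex multiplication defined over $L$ and good supersingular reduction at all primes above $p$. On the inertia group at $w$, such a character is a product of half of the fundamental characters, so its reduction is admissible.

\end{document}
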